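# Regularity and projective dimension of symmetric ideals need not be eventually linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le, Nagel, Nguyen and Römer conjectured that regularity and projective dimension are eventually linear along every invariant chain of graded ideals. We disprove both conjectures over every field, already for ideals invariant under the infinite symmetric group. There are counterexamples with two rows of variables, counterexamples among edge ideals, and counterexamples among prime ideals. In characteristic zero the two invariants can detect whether the number of columns is prime, and over $\mathbb Q$ their eventual linearity is undecidable.

## 1. Introduction

Fix a field $k$ and an integer $c\ge1$, the number of *rows*. Put
$$R_n=k[x_{i,j}:1\le i\le c,\ 1\le j\le n],\qquad R_\infty=\bigcup_nR_n .$$
A *symmetric ideal* is a homogeneous ideal $I\subset R_\infty$ that is stable under permutations of the column index $j$. We write $I_n=I\cap R_n$ and $A_n=R_n/I_n$. Regularity and projective dimension are taken over $R_n$.

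**Conjectures** ([LNNR1, Conjecture 1.1], [LNNR2, Conjecture 1.3]). *For $n\gg0$, both $\operatorname{reg}A_n$ and $\operatorname{pd}A_n$ are linear functions of $n$.*

The conjectures were made for the larger class of chains invariant under increasing maps of the columns (Inc-invariant chains). A symmetric counterexample disproves that version too.

### Previous results

Regularity has a linear upper bound, and it is eventually linear when the $A_n$ are Artinian [LNNR1]. Codimension is eventually linear; see [LNNR2] and the survey [JLR]. The main further cases known are these:

- Both conjectures hold for symmetric monomial ideals with $c=1$ (Murai [Mu]; for regularity, also Raicu [Ra]).
- Both hold for Inc-invariant chains of edge ideals with $c=1$ [HNT, HHLNN].
- The projective dimension conjecture holds for $\mathrm{GL}$-equivariant modules over $\mathbb C$, for every $c$ (Sam–Snowden [SS2]).
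- Both hold for $\mathrm{GL}$-equivariant modules with $c=1$ over infinite fields of positive characteristic (Ganapathy [Ga]).

The general conjectures are recorded as open in [HKL] (August 2026).

### New results

**Theorem A (two rows).** *Let $\zeta\in k\setminus\{0,1\}$. There is a symmetric ideal with $c=2$ such that, for all $n\ge2$,*
$$(\operatorname{reg}A_n,\ \operatorname{pd}A_n)=\begin{cases}(4n+1,\ 2n)&\text{if }\zeta^n=1,\\ (4n,\ 2n-1)&\text{otherwise.}\end{cases}$$

Taking $\zeta=-1$ disproves both conjectures when $\operatorname{char}k\neq2$. The next theorem shows that allowing a periodic error term does not repair them.

Let $\mathbb N=\{0,1,\dots\}$ and $r\geq 1$. For $P\in k[a_1,\dots,a_r]$, put $\delta_P(n)=1$ if $P(a)=0$ for some $a\in\mathbb N^r$ with $|a|:=\sum a_j=n$. Otherwise put $\delta_P(n)=0$.

**Theorem B (three rows).** *Let $k$ be any field and suppose $P(0)\ne0$. There are a symmetric ideal with $c=3$ and an integer $t$ such that, for $n\gg0$,*
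$$\operatorname{reg}A_n=2rn+t+\delta_P(n),\qquad \operatorname{pd}A_n=3n-1+\delta_P(n).$$

**Corollary.** *Let $c=3$.*

1. *Both conjectures are false over every field.*
2. *In characteristic zero there is a symmetric ideal such that, for $n\gg0$, the pair $(\operatorname{reg}A_n,\operatorname{pd}A_n)$ equals $(6n+t,\,3n-1)$ for $n$ prime and $(6n+t+1,\,3n)$ for $n$ composite. Neither function is eventually a quasi-polynomial.*
3. *No algorithm decides, from finitely many homogeneous polynomials over $\mathbb Q$ whose orbits generate $I$, whether $\operatorname{reg}A_n$ is eventually linear. The same holds for $\operatorname{pd}A_n$.*

These counterexamples extend to every larger $c$, by putting the additional variables into the ideal. They are non-reduced, but the conjectures also fail for reduced rings.

**Theorem C (edge ideals).** *Suppose $\operatorname{char}k\ne2$. For some $c$ there is a symmetric ideal generated by squarefree quadratic monomials such that, for all $n\ge2$,*
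$$(\operatorname{reg}A_n,\ \operatorname{depth}A_n)=\begin{cases}(n+2,\ n+2)&n\text{ odd},\\ (n+1,\ n)&n\text{ even.}\end{cases}$$

**Theorem D (prime ideals).** *Let $k=\mathbb C$. For some $c$ there is a symmetric prime ideal such that, for all $n\ge1$, we have $\dim A_n=2n+2$ and*
$$(\operatorname{reg}A_n,\ \operatorname{depth}A_n)=\begin{cases}(2n+2,\ 2n+2)&n\text{ odd},\\ (2n+1,\ 2n)&n\text{ even.}\end{cases}$$
*In particular, $A_n$ is Cohen–Macaulay exactly when $n$ is odd.*

We do not decide the special case $c=1$ of the conjectures, nor whether the two invariants are always linear up to a bounded error.

### The idea

Sam and Snowden [SS1, §6.4] study modules over the twisted commutative algebra $\bigoplus_nW^{\otimes n}$, where $W$ is a finite-dimensional vector space. They show that the derived category is generated by pushforwards from Grassmannians of modules built from $F\otimes Q^{\otimes n}$. Here $Q$ is the tautological quotient of $W$ and $F$ is a coherent sheaf. Homological questions thereby become questions about sheaf cohomology.

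We replace $W$ by the polynomial ring $S=R_1$, so that $R_n=S^{\otimes n}$. We replace the Grassmannian by a projective scheme $Y$ carrying a family $Q$ of quotient *rings* of $S$. The local cohomology of the pushforward is then governed by tensor powers of the fibrewise local cohomology of $Q$.

Although $Q$ is globally generated, the top-degree part of its local cohomology can be a nontrivial, numerically trivial line bundle. The cohomology of the powers of such a bundle depends arithmetically on $n$. This last phenomenon is familiar from the theory of linear series [CS].

## 2. Local cohomology of pushforwards

Let $\mathfrak m$ be the homogeneous maximal ideal of $R_n$. For a nonzero finitely generated graded $R_n$-module $M$ we use the standard formulas
$$\operatorname{reg}M=\max\{i+d:H^i_{\mathfrak m}(M)_d\ne0\},$$
$$cn-\operatorname{pd}M=\operatorname{depth}M=\min\{i:H^i_{\mathfrak m}(M)\ne0\}.$$

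Let $Y$ be a projective $k$-scheme. Let $Q=\bigoplus_{d\ge0}Q_d$ be a graded quotient algebra of $S\otimes\mathcal O_Y$, with $Q_0=\mathcal O_Y$ and each $Q_d$ locally free. For a coherent sheaf $F$ put
$$M_n=H^0(Y,F\otimes Q^{\otimes n}),$$
where tensor products of sheaves are over $\mathcal O_Y$. This is a graded $R_n$-module.

When $F=\mathcal O_Y$, the kernels of the ring maps $R_n\to M_n$ are the truncations of a symmetric ideal. Indeed, the maps commute with permutations, and $Q^{\otimes n}$ is a direct summand of $Q^{\otimes(n+1)}$. We call this the *ideal of $Q$*.

Let $\mathcal C$ be the extended Čech complex of $Q$ on the $c$ variables of $S$, and let $\mathcal H^q$ be its cohomology sheaves.

**Lemma 2.1.** *Suppose that all graded pieces of the $\mathcal H^q$ are locally free, and that $H^p(Y,F\otimes Q^{\otimes n})=0$ for $p>0$. Then there is a spectral sequence of graded vector spaces*
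$$E_2^{p,q}=\bigoplus_{q_1+\dots+q_n=q}H^p(Y,F\otimes\mathcal H^{q_1}\otimes\dots\otimes\mathcal H^{q_n})\ \Longrightarrow\ H^{p+q}_{\mathfrak m}(M_n).$$

*Proof.* The extended Čech complex of $F\otimes Q^{\otimes n}$ on all $cn$ variables is $F\otimes\mathcal C^{\otimes n}$. Its terms are finite sums of localizations of $F\otimes Q^{\otimes n}$. Cohomology on $Y$ commutes with direct limits. So these terms are acyclic, and their global sections form the extended Čech complex of $M_n$. The hypercohomology of $F\otimes\mathcal C^{\otimes n}$ is therefore $H^*_{\mathfrak m}(M_n)$.

The complex $\mathcal C$ is bounded, with flat terms and flat cohomology. Hence the Künneth formula computes the cohomology sheaves of $F\otimes\mathcal C^{\otimes n}$, and the hypercohomology spectral sequence has the stated form. ∎

### A family of quotients of $k[x,y]$

Let $S=k[x,y]$, and let $u,v$ be homogeneous coordinates on $\mathbb P^1$. Let $Y\to\mathbb P^1$ be a finite morphism, and write $\mathcal O_Y(d)$ for the pullback of $\mathcal O(d)$. The substitution $x\mapsto u$, $y\mapsto v$ gives exact sequences of vector bundles
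$$0\to S_{d-1}\otimes\mathcal O_Y(-1)\xrightarrow{\ vx-uy\ }S_d\otimes\mathcal O_Y\xrightarrow{\ \mathrm{ev}_d\ }\mathcal O_Y(d)\to0 .$$

Fix $w\ge2$ and a factorization $S_w\otimes\mathcal O_Y\twoheadrightarrow E\twoheadrightarrow\mathcal O_Y(w)$ of $\mathrm{ev}_w$ through a vector bundle $E$. Define
$$D=\ker\big(E\to\mathcal O_Y(w)\big),\qquad Q_d=\begin{cases}S_d\otimes\mathcal O_Y&d<w,\\ E&d=w,\\ \mathcal O_Y(d)&d>w.\end{cases}\tag{1}$$
The kernel of $S\otimes\mathcal O_Y\to Q$ is an ideal, because its degree $w$ part lies in $\ker\mathrm{ev}_w$. So $Q$ is a quotient algebra.

**Lemma 2.2.** *Suppose $H^1(Y,F)=0$ and $H^0(Y,F\otimes D^{\otimes j}(-1))=0$ for all $j\ge0$. Then for $n\ge1$:*

(a) *$H^0_{\mathfrak m}(M_n)=H^0(Y,F\otimes D^{\otimes n})$, concentrated in degree $wn$.*

(b) *$H^1_{\mathfrak m}(M_n)_{wn}=H^1(Y,F\otimes D^{\otimes n})$, and $H^1_{\mathfrak m}(M_n)_{wn-1}$ contains $H^1(Y,F\otimes D^{\otimes(n-1)}(-1))$.*

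(c) *$H^i_{\mathfrak m}(M_n)_d=0$ whenever $i+d>wn$ and $(i,d)\ne(1,wn)$.*

*Proof.* The sheaf $F\otimes Q^{\otimes n}$ is a quotient of a direct sum of copies of $F$, and $\dim Y\le1$. So it has no higher cohomology.

The algebra $Q$ surjects onto $\bigoplus_{d\ge0}\mathcal O_Y(d)$, with kernel concentrated in degrees at most $w$. Locally on $Y$, the target is a polynomial ring in one variable, and that variable generates the ideal $(x,y)$. Hence the only nonzero graded pieces of the $\mathcal H^q$ are
$$\mathcal H^0_w=D,\qquad \mathcal H^0_d=S_{d-1}\otimes\mathcal O_Y(-1)\ \ (1\le d<w),\qquad \mathcal H^1_d=\mathcal O_Y(d)\ \ (d<0).$$
Thus Lemma 2.1 applies.

Consider a tensor product of $n$ such pieces, of cohomological degree $q$ and internal degree $d$. There are two possibilities.

- It is $D^{\otimes n}$, and $(q,d)=(0,wn)$.
- It is a sum of bundles $D^{\otimes j}(-e)$ with $e\ge1$, and $q+d<wn$.

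In the second case its tensor product with $F$ has no global sections, because $\mathcal O_Y(-e)$ is a subbundle of a sum of copies of $\mathcal O_Y(-1)$. The spectral sequence has only the columns $p=0,1$, so it degenerates. This proves (a), and it shows that $H^i_{\mathfrak m}(M_n)=E_2^{1,i-1}$ for $i\ge1$.

Parts (b) and (c) follow. For the second assertion of (b), use the summand $D^{\otimes(n-1)}\otimes\mathcal H^0_{w-1}$. ∎

## 3. Proof of Theorem A

Take $Y=\mathbb P^1$, $F=\mathcal O$, $w=4$ and $E=\mathcal O(2)\oplus\mathcal O(2)$. Consider the surjection
$$\rho:E\to\mathcal O(4),\qquad \rho(f,g)=\zeta u^2f-v^2g.$$
Its kernel $D$ is the trivial line bundle generated by $\tau=(v^2,\zeta u^2)$.

Let $V=\{(f,g)\in H^0(E):f(0,1)=g(1,0)\}$. It has the basis
$$(u^2,0),\quad(uv,0),\quad(v^2,u^2),\quad(0,uv),\quad(0,v^2).$$
These sections generate $E$. Their images under $\rho$ are
$$\zeta u^4,\quad \zeta u^3v,\quad(\zeta-1)u^2v^2,\quad-uv^3,\quad-v^4 .$$
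Since $\zeta\ne0,1$, the map $\rho$ identifies $V$ with $H^0(\mathcal O(4))=S_4$. This gives a factorization $S_4\otimes\mathcal O\twoheadrightarrow E\twoheadrightarrow\mathcal O(4)$ of $\mathrm{ev}_4$.

Define $Q$ by (1), and let $I$ be the ideal of $Q$. Then $A_n$ is the image of $R_n$ in $M_n$. We now compute this image.

For $m\ge1$, write a section of $E^{\otimes m}(j)$ as $h=\sum h_\omega e_\omega$. Here $\omega$ runs over $\{1,2\}^m$ and each $h_\omega$ is a form of degree $2m+j$. On $H^0(E^{\otimes m})$ define
$$\lambda_m(h)=h_{1\cdots1}(0,1)-h_{2\cdots2}(1,0),\qquad V_m=\ker\lambda_m .$$

**Lemma 3.1.** *Let $m\ge1$.*

(i) *$V_m\cdot H^0(\mathcal O(j))=H^0(E^{\otimes m}(j))$ for all $j\ge1$.*

(ii) *The image of $V^{\otimes m}\to H^0(E^{\otimes m})$ is the hyperplane $V_m$.*

*Proof.* (i) It suffices to treat $j=1$. The space $V_m$ contains every $fe_\omega$ with $\omega$ nonconstant, every $fe_{1\cdots1}$ with $u\mid f$, and every $fe_{2\cdots2}$ with $v\mid f$. So the product contains all monomial sections except possibly $v^{2m+1}e_{1\cdots1}$ and $u^{2m+1}e_{2\cdots2}$. Modulo the others, these two are obtained by multiplying $v^{2m}e_{1\cdots1}+u^{2m}e_{2\cdots2}\in V_m$ by $v$ and by $u$.

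(ii) We have $V_1=V$ and $V_m\cdot V\subset V_{m+1}$. By induction it suffices to show that $V_m\cdot V$ has codimension at most one in
$$H^0(E^{\otimes(m+1)})=H^0(E^{\otimes m}(2))\oplus H^0(E^{\otimes m}(2)).$$
By (i), the products of $V_m$ with the first two and last two basis vectors of $V$ span
$$uH^0(E^{\otimes m}(1))\oplus vH^0(E^{\otimes m}(1)).$$
This is the kernel of the map $(h',h'')\mapsto(h'(0,1),h''(1,0))$ onto $k^{2^m}\oplus k^{2^m}$.

That map sends $h\cdot(v^2,u^2)$ to $(h(0,1),h(1,0))$. As $h$ ranges over $H^0(E^{\otimes m})$, these vectors fill the target. As $h$ ranges over the hyperplane $V_m$, they therefore fill a subspace of codimension at most one. ∎

Put $C_n=M_n/A_n$ and grade it by the column degrees $(d_1,\dots,d_n)$. Let $m$ be the number of $i$ with $d_i=4$, and let $j=\sum_{d_i>4}d_i$. The corresponding piece of $M_n$ is
$$\Big(\bigotimes_{d_i<4}S_{d_i}\Big)\otimes H^0(E^{\otimes m}(j)).$$
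The corresponding piece of $C_n$ is zero if $m=0$. If $m\geq1$, Lemma 3.1 shows that it is zero for $j>0$ and is $\bigotimes_{d_i<4}S_{d_i}$ for $j=0$.

So $C_n$ has finite length and top degree $4n$, and $\lambda_n$ identifies $(C_n)_{4n}$ with $k$. For $n\ge2$ we also have $(C_n)_{4n-1}\ne0$.

Since $D\cong\mathcal O_{\mathbb P^1}$, Lemma 2.2 gives $H^0_{\mathfrak m}(M_n)=k\tau^{\otimes n}$ in degree $4n$. It also gives $H^i_{\mathfrak m}(M_n)_d=0$ whenever $i+d>4n$. The long exact sequence of local cohomology now yields $H^i_{\mathfrak m}(A_n)=H^i_{\mathfrak m}(M_n)$ for $i\ge2$, together with
$$0\to H^0_{\mathfrak m}(A_n)\to k\tau^{\otimes n}\to C_n\to H^1_{\mathfrak m}(A_n)\to H^1_{\mathfrak m}(M_n)\to0 .$$
The map $k\tau^{\otimes n}\to(C_n)_{4n}$ is given by
$$\lambda_n(\tau^{\otimes n})=1-\zeta^n .$$

If $\zeta^n=1$, both $H^0_{\mathfrak m}(A_n)$ and $H^1_{\mathfrak m}(A_n)$ are nonzero with top degree $4n$. So the depth is $0$ and the regularity is $4n+1$.

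If $\zeta^n\neq1$, then $H^0_{\mathfrak m}(A_n)=0$, and $H^1_{\mathfrak m}(A_n)$ is nonzero with top degree $4n-1$. So the depth is $1$ and the regularity is $4n$. This proves Theorem A. ∎

## 4. Proof of Theorem B and the Corollary

We first construct a sequence of modules in two rows. We then use a third row to turn it into an ideal.

An *FI-module* will mean a sequence of graded $R_n$-modules $M_n$ with functorial, semilinear, degree-preserving maps $M_m\to M_n$, one for each injection $[m]\to[n]$, where $[n]=\{1,\dots,n\}$. Elements of $M_n$ have *width* $n$. The modules of §2 form FI-modules. We use the theorem of Nagel and Römer that submodules of finitely generated FI-modules are finitely generated [NR, Theorem 6.15].

### 4.1. A curve that encodes $P$

By Valiant's theorem [Va], one can effectively find $N\geq1$ and $N\times N$ matrices $B_0,\dots,B_r$ over $k$ such that
$$P(a)=\det B(a),\qquad B(a)=B_0+a_1B_1+\dots+a_rB_r .$$

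Write $\mathcal O=\mathcal O_{\mathbb P^1}$. Let $Y$ be the scheme, finite over $\mathbb P^1$, with structure sheaf $\mathcal O_Y=\mathcal O\oplus\mathcal O(-2)^r$, where the second summand is an ideal of square zero. Cover $Y$ by the two charts $u\ne0$ and $v\ne0$.

On their overlap, let $\epsilon_j$ be the section $1/(uv)$ of the $j$th copy of $\mathcal O(-2)$. Let $D_j$ be the line bundle on $Y$ with transition function $1+\epsilon_j$. For $a\in\mathbb Z^r$, the bundle $D^a=\bigotimes_jD_j^{a_j}$ has transition function $1+\sum a_j\epsilon_j$.

Make $G=\mathcal O^N\oplus\mathcal O(-2)^N$ into an $\mathcal O_Y$-module by letting a local section $\phi$ of the $j$th copy of $\mathcal O(-2)$ act by $(g,h)\mapsto(0,\phi B_jg)$. Let $F$ be obtained by regluing $G$ on the overlap along the $\mathcal O_Y$-linear automorphism
$$(g,h)\mapsto\big(g,\ h+B_0g/(uv)\big).$$
Then $F\otimes D^a$ is obtained by the same regluing with $B(a)$ in place of $B_0$. As a sheaf on $\mathbb P^1$, it is an extension
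$$0\to\mathcal O(-2)^N\to F\otimes D^a\to\mathcal O^N\to0.\tag{2}$$
The class of $1/(uv)$ spans $H^1(\mathcal O(-2))$, so the connecting map of (2) is $\pm B(a)$. Therefore
$$\begin{gathered}H^0(F\otimes D^a)=\ker B(a),\qquad H^1(F\otimes D^a)=\operatorname{coker}B(a),\\ H^0(F\otimes D^a(-1))=0,\qquad H^1(F\otimes D^a(-1))\ne0 .\end{gathered}\tag{3}$$
In particular $H^1(F)=0$, because $P(0)\ne0$.

The sheaf $D_j(1)$ is an extension of $\mathcal O(1)$ by $\mathcal O(-1)^r$. So $u$ and $v$ lift to global sections of $D_j(1)$, and the lifts generate it by Nakayama's lemma. This gives exact sequences
$$0\to D_j^{-1}(-2)\to\mathcal O_Y(-1)^2\to D_j\to0 .$$
Put $w=2r$, so that $\dim S_{w-1}=2r$. Summing over $j$ and choosing a basis of $S_{w-1}$, we obtain subbundles
$$K=\bigoplus_jD_j^{-1}(-2)\ \subset\ S_{w-1}\otimes\mathcal O_Y(-1)\ \subset\ S_w\otimes\mathcal O_Y .$$
Let $E=(S_w\otimes\mathcal O_Y)/K$ and define $Q$ by (1). Then $D=\bigoplus_jD_j$. Thus $D^{\otimes n}$ is a sum of the bundles $D^a$ with $a\in\mathbb N^r$ and $|a|=n$, and each of these occurs.

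**Lemma 4.1.** *The FI-module $M_n=H^0(Y,F\otimes Q^{\otimes n})$ is finitely generated, and for $n\ge1$,*
$$\operatorname{reg}M_n=2rn+\delta_P(n),\qquad\operatorname{depth}M_n=1-\delta_P(n).$$

*Proof.* The formulas follow from (3) and Lemma 2.2, once finite generation is known.

Put $M^{[j]}_n=H^0(Y,F\otimes Q^{\otimes n}(j))$. Let $\mathfrak q$ be the kernel of $S\otimes\mathcal O_Y\to Q$. Its graded pieces are $K$ in degree $w$ and $S_{d-1}\otimes\mathcal O_Y(-1)$ in each degree $d>w$.

The inclusion of $\mathfrak q$ is locally split over $\mathcal O_Y$. Hence the complex
$$F\otimes[\,\mathfrak q\to S\otimes\mathcal O_Y\,]^{\otimes n}$$
resolves $F\otimes Q^{\otimes n}$. Its terms in homological degrees at most $2$ are sums of sheaves $F\otimes D^a(-e)$ with $e\le4$.

After twisting by $j\ge5$, these terms have no $H^1$, by (2). Neither do their quotients, since $Y$ is a curve. Taking global sections therefore gives a presentation of $M^{[j]}$ for $j\ge5$. The generators are $H^0(F(j))$, in width $0$. The relations are
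$$H^0(F\otimes\mathfrak q(j))\subset H^0(F(j))\otimes S,$$
in width $1$. This $S$-module of relations is generated in degrees $w$ and $w+1$, since in degree $d>w$ it equals $H^0(F(j-1))\otimes S_{d-1}$.

Dualizing the linear resolution of $(u,v)^5$ gives an exact sequence of bundles $0\to\mathcal O\to\mathcal O(5)^6\to\mathcal O(6)^5\to0$. Hence
$$M=\ker\big((M^{[5]})^6\to(M^{[6]})^5\big).\tag{4}$$
So $M$ is finitely generated by [NR]. ∎

### 4.2. From modules to ideals

Write $R_n[z]=R_n[z_1,\dots,z_n]$ for the polynomial ring with one more row.

**Lemma 4.2.** *Let $M$ be a finitely generated FI-module in $c$ rows, with $M_n\neq0$ for $n\gg0$. There are a symmetric ideal $I$ in $c+1$ rows and an integer $t$ such that, for $n\gg0$, there are exact sequences*
$$0\to M_n(-t)\to R_n[z]/I_n\to Z_n\to0 .$$
*Here the $z_i$ act by zero on $M_n$. The module $Z_n$ is Cohen–Macaulay of dimension $cn$, and its regularity is bounded independently of $n$.*

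*Proof.* Choose $s\ge2$ and homogeneous elements $g_1,\dots,g_p\in M_s$ such that the elements $\varepsilon(g_l)$, for injections $\varepsilon:[s]\to[n]$, generate $M_n$ for all $n\ge s$. Order them so that their degrees satisfy $d_1\ge\dots\ge d_p$. For large $t$, define
$$\mu_l=z_1^{\,l}z_2^{\,l+1}\cdots z_{s-1}^{\,l+s-2}\,z_s^{\,b_l},$$
where $b_l$ is determined by $\deg\mu_l=d_l+t$.

The exponents of each $\mu_l$ are strictly increasing. As $l$ grows, the smallest exponent strictly increases and the largest strictly decreases. So the monomials $\varepsilon(\mu_l)$ are pairwise distinct, and none divides another.

Let $J_n\subset R_n[z]$ be generated by the $\varepsilon(\mu_l)$ and by all monomials in the $z_i$ of degree $d_1+t+1$. Then $Z_n=R_n[z]/J_n$ is the tensor product of $R_n$ with an Artinian algebra of top degree at most $d_1+t$. So it has the stated properties.

The module $J_n/(z_1,\dots,z_n)J_n$ is free over $R_n$ on the minimal monomial generators of $J_n$, and these include all the $\varepsilon(\mu_l)$. Send $\varepsilon(\mu_l)$ to $\varepsilon(g_l)$, and send the other minimal generators to zero. For $n\ge s$ this defines surjections $J_n\to M_n(-t)$ that are compatible with injections of the columns. Let $I'_n$ be the kernel, and let $I=\bigcup_nI'_n$. This is a symmetric ideal.

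It remains to show that $I_n=I'_n$ for $n\gg0$. By [NR], the FI-module $(I_n)$ has finitely many generators. They all lie in $I'_{n_0}$ for some $n_0$ at least as large as their widths. Every injection $[m]\to[n]$ with $m\le n_0\le n$ extends to $[n_0]$. Hence $I_n=I'_n$ for $n\ge n_0$. ∎

*Proof of Theorem B.* Apply Lemma 4.2 to the module of Lemma 4.1, and take $n\gg0$. Since $\operatorname{depth}Z_n\ge2>\operatorname{depth}M_n$, we get
$$\operatorname{depth}A_n=\operatorname{depth}M_n=1-\delta_P(n).$$
Since $\operatorname{reg}Z_n$ is bounded and $\operatorname{reg}M_n\to\infty$, we get $\operatorname{reg}A_n=\operatorname{reg}M_n+t$. ∎

### 4.3. Proof of the Corollary

For part 2, take
$$P=(a_1+2)(a_2+2)-(a_1+a_2+a_3).$$
Then $P(0)=4$, and $\delta_P(n)=1$ exactly when $n$ is composite. This function is bounded and is not eventually periodic, so it is not eventually a quasi-polynomial.

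This also proves part 1 in characteristic zero. In characteristic $p$, take $r=1$ and $P=a_1-1$. Then $\delta_P(n)=1$ exactly when $n\equiv1\pmod p$.

For part 3, we first check that the construction is effective over $\mathbb Q$. The presentations of $M^{[5]}$ and $M^{[6]}$, and the map in (4), are computed by linear algebra with sections of explicit bundles on $\mathbb P^1$.

Morrow and Nagel [MN, §§3–4] give algorithms for Gröbner bases and syzygies in finitely generated free OI-modules over $(R_n)$. OI-modules are defined like FI-modules, using only increasing injections. A finitely generated free FI-module is a finitely generated free OI-module, and OI-generators of an FI-submodule are also FI-generators. So these algorithms compute kernels of maps between finitely presented FI-modules.

We can thus compute the $g_l$ and finitely many generators for the relations among them. The ideal $I$ of Lemma 4.2 is generated by the finitely many orbits of the following elements:

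- the monomials $z_i\mu_l$ with $i\le s+1$;
- the monomials in the $z_i$ of degree $d_1+t+1$;
- the polynomials $\sum f_{\varepsilon,l}\,\varepsilon(\mu_l)$, one for each generating relation $\sum f_{\varepsilon,l}\,\varepsilon(g_l)=0$.

Now let $H\in\mathbb Z[a_1,\dots,a_m]$ with $H(0)\ne0$, and put
$$P(a,b,b')=H(a)^2+(|a|+b-b')^2 .$$
Then $\delta_P(n)=1$ exactly when $n$ is even and $H$ has a zero $a\in\mathbb N^m$ with $|a|\le n/2$. So each of $\operatorname{reg}A_n$ and $\operatorname{pd}A_n$ is eventually linear if and only if $H$ has no zero in $\mathbb N^m$. By the negative solution of Hilbert's tenth problem [Ma], this condition is undecidable. ∎

## 5. Proof of Theorem C

We use a simplicial version of the construction, in which fibrewise joins replace fibrewise tensor powers.

Let $B$ be a flag triangulation of $\mathbb{RP}^2$, for example any barycentric subdivision. Let $p:\tilde B\to B$ be its double cover by a triangulated $2$-sphere, with deck involution $\iota$. Let $c$ be the number of vertices of $\tilde B$. Index the variables of $R_n$ by pairs $(v,i)$, where $v$ is a vertex of $\tilde B$ and $i\in[n]$.

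Call two distinct pairs $(v,i)$ and $(v',i')$ *compatible* in the following cases:

- $i=i'$, and $v,v'$ are adjacent in $\tilde B$;
- $i\ne i'$, and $p(v),p(v')$ are equal or adjacent in $B$.

Let $I$ be generated by the products of two distinct incompatible variables. This is a symmetric ideal.

Since $B$ is flag, $A_n$ is the Stanley–Reisner ring of the following flag complex $\Delta_n$. Its faces are the tuples $\Phi=(\tau_1,\dots,\tau_n)$ of possibly empty faces of $\tilde B$ such that $\bigcup_ip(\tau_i)$ is a face of $B$. Hochster's formula for local cohomology [BH, Theorem 5.3.8] gives
$$\operatorname{reg}A_n=\max\,(j+1),\qquad\operatorname{depth}A_n=\min\,(|\Phi|+j+1).\tag{5}$$
Both extrema range over the pairs $(\Phi,j)$ with $\tilde H^j(\operatorname{lk}\Phi;k)\ne0$, and $|\Phi|$ is the number of vertices of $\Phi$.

**Nonempty faces.** Let $\sigma=\bigcup_ip(\tau_i)\neq\emptyset$. Call column $i$ *used* if $\tau_i\ne\emptyset$, and let $s$ be the number of used columns.

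Suppose first that $p(\tau_i)\ne\sigma$ for some used column $i$. Choose a vertex $v\notin\tau_i$ in the lift of $\sigma$ containing $\tau_i$. Then $(v,i)$ can be added to every face containing $\Phi$. So $\operatorname{lk}\Phi$ is a cone and contributes nothing to (5).

Otherwise $|\Phi|=s|\sigma|$. Say that a vertex of a complex is *dominated* by another if its link is a cone with the other as apex. Deleting a dominated vertex preserves the homotopy type. Fix a vertex $b\in\sigma$. In $\operatorname{lk}\Phi$ we have the following dominations.

- In an unused column $i$, a vertex $(v,i)$ with $p(v)\ne b$ is dominated by $(v_0,i)$, where $v_0$ is the lift of $b$ adjacent to $v$.
- Each used column has exactly one vertex over each vertex of $\operatorname{lk}_B\sigma$, and no others. Vertices in different used columns that lie over the same vertex of $B$ dominate each other.

We may therefore keep only the first used column and the two lifts of $b$ in each unused column. What remains is the join of $\operatorname{lk}_B\sigma$ with $n-s$ copies of the $0$-sphere. This is a sphere of dimension $j=2-|\sigma|+n-s$. Hence
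$$j+1\le n+1,\qquad|\Phi|+j+1=n+2+(s-1)(|\sigma|-1)\ge n+2 .$$
Both inequalities are equalities when $\Phi$ is a vertex.

**The empty face.** Let $O_n$ be the boundary of the $n$-dimensional cross-polytope, with vertices $(i,\pm)$. Let $\Gamma_n$ be the complex whose faces are the subsets of the sets $\tilde\sigma\times\rho$, for faces $\tilde\sigma\in\tilde B$ and $\rho\in O_n$. The map
$$(v,(i,+))\mapsto(v,i),\qquad(v,(i,-))\mapsto(\iota v,i)$$
is a double cover $\Gamma_n\to\Delta_n$. Indeed, the two lifts of a nonempty face $\Phi$ correspond to the two lifts of $\sigma$. The deck involution acts by $\iota$ on $\tilde B$ and antipodally on $O_n$.

The two projections give an equivariant map from the poset of nonempty faces of $\Gamma_n$ to the product of those of $\tilde B$ and $O_n$. The preimage of the set of elements below $(\tilde\sigma,\rho)$ is the face poset of the simplex on $\tilde\sigma\times\rho$, which is contractible. By Quillen's fibre lemma [Qu, Proposition 1.6], the map is a homotopy equivalence. Since $\operatorname{char}k\ne2$,
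$$H^*(\Delta_n;k)=H^*(\mathbb S^2\times\mathbb S^{n-1};k)^{\mathbb Z/2}.$$
The involution has degree $-1$ on $\mathbb S^2$ and degree $(-1)^n$ on $\mathbb S^{n-1}$. So $\tilde H^j(\Delta_n;k)$ is nonzero exactly for $j=n-1$ when $n$ is even, and exactly for $j=n+1$ when $n$ is odd.

Substituting the two computations into (5) proves Theorem C. ∎

## 6. Proof of Theorem D

Let $Y$ be a complex Enriques surface and let $\eta=\omega_Y$. Then $\eta^2\cong\mathcal O_Y$. The cohomology of $\mathcal O_Y$ is $\mathbb C$, in degree $0$, and the cohomology of $\eta$ is $\mathbb C$, in degree $2$.

Choose a line bundle $L$ such that, for all $d\ge1$ and $b,b'\in\{0,1\}$:

(i) $L\otimes\eta^b$ is globally generated;

(ii) $L^d\otimes\eta^b$ has no higher cohomology;

(iii) $H^0(L\otimes\eta^b)\otimes H^0(L^d\otimes\eta^{b'})\to H^0(L^{d+1}\otimes\eta^{b+b'})$ is surjective.

A sufficiently high power of an ample bundle has these properties. Conditions (i) and (ii) follow from Serre's theorems. Fujita's theorem [La, Theorem 1.4.35] says that Serre vanishing holds uniformly under twists by nef line bundles. Applied to the ideal sheaf of the diagonal in $Y\times Y$, it gives (iii).

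Let
$$T=\mathbb C[x,y,z]/(y^2z-x^3-z^3),$$
with the involution $y\mapsto-y$. This ring is a domain, and it is free over $\mathbb C[y,z]$ with basis $1,x,x^2$. So its only nonzero local cohomology module at the origin is $H=H^2_{T_+}(T)$, with basis
$$x^ay^{-i}z^{-j}\qquad(0\le a\le2,\ \ i,j\ge1).$$
Thus $H_d\ne0$ exactly when $d\le0$. The line $H_0$ is spanned by $x^2/(yz)$, which is anti-invariant.

For a graded vector space $W=W^+\oplus W^-$ with an involution, put
$$\widetilde W=\bigoplus_dL^d\otimes\big((W_d^+\otimes\mathcal O_Y)\oplus(W_d^-\otimes\eta)\big).$$
This is an exact tensor functor. Let $Q=\widetilde T$ and $S=\operatorname{Sym}H^0(Y,Q_1)$. By (i), $Q$ is a quotient of $S\otimes\mathcal O_Y$. Let $I$ be the ideal of $Q$, and take $F=\mathcal O_Y$.

**The ideal is prime.** The multiplication map $((T^{\otimes n})_1)^{\otimes d}\to(T^{\otimes n})_d$ is surjective and splits equivariantly. So $((Q^{\otimes n})_1)^{\otimes d}\to(Q^{\otimes n})_d$ is a split surjection. Together with (iii), this shows that $M_n$ is generated as an algebra in degree one. Hence $A_n=M_n$.

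This ring embeds in the generic stalk $\mathbb C(Y)\otimes T^{\otimes n}$ of $Q^{\otimes n}$, which is a domain. So every $I_n$ is prime, and therefore $I$ is prime.

**Local cohomology.** Locally on $Y$ we have $Q\cong T\otimes\mathcal O_Y$, and $S_1$ generates the irrelevant ideal. Hence $\mathcal H^2=\widetilde H$, and the other $\mathcal H^q$ vanish. By (ii) and the vanishing of $H^{>0}(\mathcal O_Y)$, Lemma 2.1 applies. It gives
$$H^{2n+p}_{\mathfrak m}(A_n)=H^p(Y,\widetilde H^{\otimes n}).$$

The sheaf $\widetilde H^{\otimes n}$ vanishes in positive degrees. In each degree $d<0$ it is a nonzero sum of bundles $L^d\otimes\eta^b$. By (i), (ii) and Serre duality, these have nonzero $H^2$ and no other cohomology. In degree $0$ the sheaf is $\eta^n$.

If $n$ is odd, the only nonzero local cohomology module is therefore $H^{2n+2}_{\mathfrak m}(A_n)$, and its top degree is $0$.

If $n$ is even, there are exactly two. One is $H^{2n}_{\mathfrak m}(A_n)=\mathbb C$, in degree $0$. The other is $H^{2n+2}_{\mathfrak m}(A_n)$, with top degree $-1$. This proves Theorem D. ∎

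## References

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, revised edition, Cambridge University Press, 1998.

[CS] S. D. Cutkosky, V. Srinivas, On a problem of Zariski on dimensions of linear systems, *Ann. of Math.* 137 (1993).

[Ga] K. Ganapathy, Resolutions of symmetric ideals via stratifications of derived categories, arXiv:2407.16071.

[HHLNN] Hoa, Hoang, Le, Nguyen, Nguyen, Asymptotic depth of invariant chains of edge ideals, preprint, 2024.

[HKL] Hoang, Koley, Le, Invariant chains of graphs, arXiv:2608.17354.

[HNT] D. T. Hoang, H. D. Nguyen, Q. H. Tran, Asymptotic regularity of invariant chains of edge ideals, arXiv:2212.06621.

[JLR] M. Juhnke-Kubitzke, D. V. Le, T. Römer, Asymptotic behavior of symmetric ideals: a brief survey, arXiv:2009.03617.

[La] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

[LNNR1] D. V. Le, U. Nagel, H. D. Nguyen, T. Römer, Castelnuovo–Mumford regularity up to symmetry, *Int. Math. Res. Not.* (2021), arXiv:1806.00457.

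[LNNR2] D. V. Le, U. Nagel, H. D. Nguyen, T. Römer, Codimension and projective dimension up to symmetry, *Math. Nachr.* 293 (2020).

[Ma] Yu. Matiyasevich, *Hilbert's tenth problem*, MIT Press, 1993.

[MN] M. Morrow, U. Nagel, Computing Gröbner bases and free resolutions of OI-modules, arXiv:2303.06725.

[Mu] S. Murai, Betti tables of monomial ideals fixed by permutations of the variables, arXiv:1907.09727.

[NR] U. Nagel, T. Römer, FI- and OI-modules with varying coefficients, *J. Algebra* 535 (2019), arXiv:1710.09247.

[Qu] D. Quillen, Homotopy properties of the poset of nontrivial $p$-subgroups of a group, *Adv. Math.* 28 (1978).

[Ra] C. Raicu, Regularity of $\mathfrak S_n$-invariant monomial ideals, *J. Combin. Theory Ser. A* 177 (2021).

[SS1] S. V Sam, A. Snowden, GL-equivariant modules over polynomial rings in infinitely many variables. II, arXiv:1703.04516.

[SS2] S. V Sam, A. Snowden, A note on projective dimension over twisted commutative algebras, arXiv:2207.05860.

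[Va] L. G. Valiant, Completeness classes in algebra, *Proc. 11th ACM Symposium on Theory of Computing*, 1979.
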